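# Gaps of arbitrary shape in a sea of dimers bounded by an arctic curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider finitely many gaps, of arbitrary shapes and total charge zero, in the liquid region of a large polygon on the triangular lattice. We find the asymptotics of their correlation, including the multiplicative constant, at all separations up to the size of the polygon. Apart from one-point factors, it is the square root of the Coulomb product of the gaps and their mirror images in the arctic curve, with distances measured in the Kenyon–Okounkov conformal coordinate. We deduce this from one asymptotic property of the region without gaps. That property holds for all hexagons and for a family of polygons with arbitrarily many sides.

## 1. Introduction

Fisher and Stephenson [17] asked how the number of dimer coverings of a large region changes when two vertices are removed. Ciucu extended the question to any finite system of gaps, and conjectured [3] that their correlation in the bulk obeys Coulomb's law. He proved this for wide classes of gaps of even charge [2, 4], for collinear gaps on the square lattice [5], and for certain gaps on doubly periodic graphs [9]. Dubédat [15] settled the case of unit gaps on the square lattice and on a class of isoradial graphs.

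Near a boundary, the known answers are given by the method of images. This was shown for a zig-zag line in [2], for a free line in [12], and by Ciucu and Fischer [10] for a triangular gap of side two in a $60^\circ$ angle, where five images appear. A conjecture for general regions with zig-zag and free sides is stated in [6]. In all these settings the sea of dimers is homogeneous.

The general question, as posed in [8], is how the number of tilings of a region changes when gaps are moved around in it. Already for a hexagon the sea is not homogeneous. It freezes outside an arctic curve [13], and inside that curve the lozenge densities vary from point to point. Product formulas give answers for special positions of the gaps, such as the axis of an Aztec rectangle [7] or a symmetric arrangement in a hexagon [11]. Exact determinants for hexagons with holes are given in [18].

In this paper we show that the method of images survives in this setting, for gaps of any shape, any charge and any position in the liquid region. The mirror is the arctic curve, and reflection takes place in the complex structure of Kenyon and Okounkov [22]. The main result (Theorem 2.1) applies to every sequence of regions whose inverse Kasteleyn matrix has the asymptotic form (2.1) below. By a theorem of Petrov [25], this includes all hexagons and a family of polygons with any number $3k$ of sides. One consequence is that, at the center of a regular hexagon of side $N$, Coulomb's law holds at distances $o(N^{2/3})$ and acquires an explicit correction at distances of order $N^{2/3}$.

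The main difficulty comes from gaps of odd charge, which change the Kasteleyn signs along a macroscopic cut. We move such gaps one step at a time and study two-valued discrete holomorphic functions. This idea is due to Dubédat [15] and, for the Ising model, to Chelkak, Hongler and Izyurov [1]. Here we move two gaps at once, using a determinant identity of the kind behind Kuo's condensation [23]. The inhomogeneous background then cancels, and we recover it at the end by fusing odd gaps into even ones. Our a priori bound is proved by a blow-up argument, a standard device for elliptic equations. The use of a Toeplitz determinant for the constant goes back to Lenard [24].

## 2. Statement of the main result and physical interpretation

Draw the triangular lattice in $\mathbb C$ with unit sides, a vertex at $0$, and one family of horizontal lines. Identify each unit triangle with its centroid. Up-pointing triangles are *white* and have charge $1$. Down-pointing ones are *black* and have charge $-1$. The neighbors of a white triangle $w$ are $w+e_j$, where
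$$e_1=e^{\pi i/6}/\sqrt3,\qquad e_2=e^{5\pi i/6}/\sqrt3,\qquad e_3=-i/\sqrt3 .$$
Put $E_1=e_2-e_3$, $E_2=e_3-e_1$ and $E_3=e_1-e_2=1$. A *gap* is a finite set of unit triangles together with a marked point. Its charge is the sum of the charges of its triangles. We write $\mathrm M(D)$ for the number of lozenge tilings of $D$.

Let $D_N$ be simply connected tileable regions. Let $K$ be the adjacency matrix of the dual graph of $D_N$, with white rows and black columns. We call the sequence *regular* if there are

- an open set $L$, each compact subset of which lies in $D_N/N$ for large $N$,
- a diffeomorphism $\zeta$ of $L$ onto the upper half-plane, and
- smooth functions $S,A,B:L\to\mathbb C$, with $A$ and $B$ nowhere zero,

that have the following two properties.

(a) The numbers $t_j=\exp(\partial_{e_j}S)$, $j=1,2,3$, have non-real ratios.

(b) Write $\zeta_z=\zeta(z/N)$, $F(z)=A(z/N)e^{NS(z/N)}$ and $H(z)=B(z/N)e^{-NS(z/N)}$. For some $\delta_0\in(0,1]$,
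$$K^{-1}(b,w)=\frac1N\operatorname{Re}\left[F(b)\left(\frac{H(w)}{\zeta_b-\zeta_w}+\frac{\overline{H(w)}}{\zeta_b-\bar\zeta_w}\right)\right]+O\!\left(\frac{|F(b)H(w)|}{N^{1+\delta_0}}\right),\tag{2.1}$$
uniformly when $b/N$ and $w/N$ stay in a compact subset of $L$ and stay a positive distance apart.

We call $L$ the *liquid region* and its boundary the *arctic curve*. Asymptotics of this form were found by Kenyon [21] for regions without frozen parts.

**Polygons.** Fix rational numbers $a_1<b_1<\dots<a_k<b_k$ with $\sum(b_i-a_i)=1$, and let $N$ run over multiples of their common denominator. Let $D_N$ be the trapezoid of height $N$ (in lattice rows) with long base $[Na_1,Nb_k]$, from which the triangles with bases $[Na_i,Nb_i]$ are removed. This is a $3k$-gon, and $k=2$ gives all hexagons.

These sequences are regular, by the following results of Petrov [25]. In his oblique coordinates $(\chi,\eta)$, the liquid region is mapped diffeomorphically onto the upper half-plane by a root $\zeta$ of
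$$(\zeta-\chi)\prod_i(\zeta-a_i)=(\zeta-\chi+1-\eta)\prod_i(\zeta-b_i).\tag{2.2}$$
By [25, §2.3], $K^{-1}$ equals a contour integral kernel, up to alternating signs. By [25, Proposition 4.11], for separated liquid points this kernel is the sum of four saddle point contributions, with an error smaller by a power of $N$. The saddle points are $\zeta_b$ or $\bar\zeta_b$ in one variable and $\zeta_w$ or $\bar\zeta_w$ in the other.

Each contribution is $N^{-1}$ times a factor depending on $b$ and a factor depending on $w$, divided by the difference of the two saddle points. Conjugate saddle points give conjugate factors. The factors are smooth nonvanishing amplitudes times $e^{\mp N\mathcal S}$, where, with $\Upsilon(u)=u\log u$,
$$\mathcal S=\Upsilon(\zeta-\chi)-\Upsilon(\zeta-\chi+1-\eta)+\Upsilon(1-\eta)+\sum_i\big(\Upsilon(b_i-\zeta)-\Upsilon(a_i-\zeta)\big).$$
This is (2.1), a formula whose shape is symmetric in the two colors. The alternating signs are absorbed by adding an imaginary linear function to $S$. The $t_j$ are proportional to $\zeta-\chi+1-\eta$, $\chi-\zeta$ and $\eta-1$, so (a) holds as well.

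For any regular sequence, Lemma 3.1 shows that
$$t_1+t_2+t_3=0,\qquad \partial_{E_j}\zeta=\mu\,t_j\quad(j=1,2,3),\tag{2.3}$$
where $\mu$ is smooth and nowhere zero. Thus the $t_j$ are the sides of a triangle. Denote its angles, opposite to these sides, by $\pi p_1,\pi p_2,\pi p_3$. The $p_j$ are the local densities of the three kinds of lozenges. Finally, set
$$V(z)=\tfrac12\log|H(z)/F(z)|.$$

**Theorem 2.1.** *Let $(D_N)$ be regular and let $U\subset L$ be compact. Let $O_1,\dots,O_n$ be gaps of fixed shapes, whose charges $q_1,\dots,q_n$ have sum zero. Translate them so that their marked points $x_1,\dots,x_n$ lie in $NU$. Put $\zeta_i=\zeta_{x_i}$, and define the image charges by $\zeta_{n+i}=\bar\zeta_i$ and $q_{n+i}=q_i$. Then, uniformly as $N$ and the mutual distances of the $x_i$ tend to infinity,*
$$\frac{\mathrm M\big(D_N\setminus(O_1\cup\dots\cup O_n)\big)}{\mathrm M(D_N)}=\Big(\prod_{i=1}^n c\big(O_i;p(x_i/N)\big)+o(1)\Big)\,\mathcal P,\tag{2.4}$$
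*where*
$$\mathcal P=\prod_{i=1}^n e^{q_iV(x_i)}\left|\frac{\mu(x_i/N)}N\right|^{q_i^2/4}\ \sqrt{\prod_{1\le i<j\le 2n}|\zeta_i-\zeta_j|^{\frac12q_iq_j}}.\tag{2.5}$$
*The constant $c(O;p)\ge0$ depends only on the shape of the marked gap $O$ and on $p$, and is continuous in $p$. For a triangle of side $k$, marked at its centroid, it equals*
$$c_k(p)=\frac{G(1+k/2)^2}{(2\pi)^{k/2}}\prod_{j=1}^3(2\sin\pi p_j)^{k^2/12},\tag{2.6}$$
*where $G$ is the Barnes function.*

**Remark 1.** Each gap has an image of the same sign across the arctic curve. The square root in (2.5) plays the role of the sixth root in [10]. Formally, a $60^\circ$ angle has $\zeta=z^3$ and constant $V$. For one gap of charge two, (2.5) then becomes a multiple of $|z|^2|\operatorname{Im}z^3|$, which is the polynomial found in [10].

The factor $e^{qV}$ is invisible in that setting. It describes an external field, created by the limit shape. Indeed, $\partial_{e_j}V=-\log|t_j|+O(1/N)$, and the $|t_j|$ are proportional to $\sin\pi p_j$ and have product $1$.

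**Corollary 2.2.** *Let $D_N$ be the regular hexagon of side $N$ centered at $0$. If $x_i=O(N^{2/3})$ and the mutual distances tend to infinity, then the ratio in (2.4) equals*
$$\Big(\prod_i c\big(O_i;\tfrac13,\tfrac13,\tfrac13\big)+o(1)\Big)\exp\Big(\sum_i\frac{q_i\operatorname{Im}x_i^3}{3\sqrt3\,N^2}\Big)\prod_{i<j}|x_i-x_j|^{\frac12q_iq_j}.$$

At these densities (2.6) equals $3^{k^2/8}G(1+k/2)^2/(2\pi)^{k/2}$, the constant conjectured in [11].

## 3. Determinants and approximate solutions

From now on $U,U_1,\dots$ are preimages under $\zeta$ of closed discs in the upper half-plane. Implied constants may depend on these sets and on the number of unit triangles removed. We write $\langle z\rangle=1+|z|$ and $\Lambda(z)=\exp(N\operatorname{Re}S(z/N))$.

Let $X\subset NU$ be a set of unit triangles of total charge zero. We call its elements *monomers*, and write $q_x$ for the charge of $x$. We say that $X$ is *$\ell$-separated* if its mutual distances are at least $\ell$.

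For each $x\in X$, attach to the dual graph a pendant vertex $x^*$ of the opposite color, joined only to $x$ and regarded as located at $x$. Choose a hexagonal face $f_x$ containing $x$. Give signs to the edges so that their product around each face $f$ is $(-1)^{\#\{x:f_x=f\}}$. Let $K_X$ be the signed adjacency matrix. Then
$$|\det K_X|=\mathrm M(D_N\setminus X).\tag{3.1}$$
To see this, recall that a cycle of length $2l$ in the honeycomb encloses a number of vertices congruent to $l+1$ modulo $2$. For an alternating cycle of two matchings of $D_N\setminus X$, the enclosed vertices not in $X$ are matched among themselves. The product of the signs along the cycle is therefore $(-1)^{l+1}$, which is Kasteleyn's condition.

Two choices of signs with the same faces differ by multiplying rows and columns by $\pm1$. Enlarging $U$ slightly, we may take all signs outside $NU$ positive. Equivalently, $K_X$ acts on two-valued functions that change sign around each $f_x$.

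For a white $w$, the ratio $H(w+1)/H(w)$ is uniformly non-real, by (a). So by (2.1), for each $c\in\mathbb C$, some real combination $u$ of the columns $w$ and $w+1$ of $K^{-1}$ satisfies
$$u(z)=\operatorname{Re}\left[F(z)f_c(\zeta_z)\right]+O\big(|c|N^{-\delta_0}\Lambda(z)\big),\qquad f_c(\zeta)=\frac c{\zeta-\zeta_w}+\frac{\bar c}{\zeta-\bar\zeta_w},\tag{3.2}$$
at macroscopic distance from $w$.

**Lemma 3.1.** *The relations (2.3) hold. Put $F^\dagger(z)=(\mu/A)(z/N)\,e^{-NS(z/N)}$. Suppose that $f$ is a holomorphic function of $\zeta_z$, with $|f|\le1$, on a disc of radius $d\ge1$ in $NU$. Then at the center of the disc*
$$K(Ff)=O(\Lambda/d^2),\qquad K^T(F^\dagger f)=O(\Lambda^{-1}/d^2).$$

*Proof.* Write $\partial_j=\partial_{e_j}$ and $\mathcal T\varphi=\sum_jt_j\big(\partial_j\varphi+\tfrac12(\partial_j^2S)\varphi\big)$. For smooth $\varphi$ on $L$, Taylor's formula gives
$$\begin{aligned}K(e^{NS}\varphi)&=e^{NS}\Big(\varphi\sum t_j+N^{-1}\mathcal T\varphi+O(N^{-2})\Big),\\ K^T(e^{-NS}\varphi)&=e^{-NS}\Big(\varphi\sum t_j-N^{-1}\mathcal T\varphi+O(N^{-2})\Big).\end{aligned}\tag{3.3}$$
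We also have
$$\varphi\,\mathcal T\psi+\psi\,\mathcal T\varphi=\sum_j\partial_j(t_j\varphi\psi).\tag{3.4}$$

Let $u$ be as in (3.2), with $w/N$ converging. Away from $w$ we have $Ku=0$, hence $\operatorname{Re}[Ff_c\sum t_j]=o(\Lambda)$. The real-linear map $c\mapsto f_c(\zeta)$ is invertible, since $|\zeta-\zeta_w|<|\zeta-\bar\zeta_w|$. Therefore $\sum t_j=0$.

Next, sum $Ku=0$ against $e^{-NS}\psi$, where $\psi$ is smooth and has compact support away from the pole. By (3.3),
$$N^{-2}\sum_b\Big(Af_c+\overline{Af_c}\,e^{-2iN\operatorname{Im}S}\Big)\mathcal T\psi\to0 .$$
The oscillating part tends to zero, because the ratio of its phases at horizontal neighbors stays away from $1$. By (3.4), we get $\mathcal T(Af_c)=0$.

Complex combinations of the $f_c$ give both $1/(\zeta-\zeta_w)$ and $1/(\zeta-\bar\zeta_w)$. It follows that $\mathcal TA=0$ and $\sum t_j\partial_j\zeta=0$. The last equation, together with $\sum t_j=0$, says that $(\partial_{E_j}\zeta)_j$ is proportional to $(t_j)_j$. This proves (2.3).

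Since $\sum_j\partial_j(\mu t_j)=\sum_j\partial_{e_j}\partial_{E_j}\zeta=0$, identity (3.4) gives $\mathcal T(\mu/A)=0$. So $\mathcal T$ annihilates both $Af$ and $\mu f/A$. By Cauchy's estimates, the remainders in (3.3) are $O(d^{-2})$ for these two functions. ∎

## 4. Exact formulas for a single monomer

In this section the $t_j$ are constant and we work in the whole plane. Let $\sigma$ be the real-linear form $dS$, so that $e^{\sigma(e_j)}=t_j$. Let $\xi$ be the real-linear form with $\xi(E_j)=t_j/t_3$. Use the coordinates
$$b(n,k)=b(0,0)+n(e_1-e_2)+k(e_3-e_2),\qquad w(n,k)=b(n,k)-e_2 .$$
Then $(Ku)(w(n,k))=u(n,k)+u(n+1,k)+u(n,k+1)$.

Put $y=-1-\lambda$, $\lambda_0=t_1/t_2$ and $y_0=t_3/t_2$. The points $\lambda_0,\bar\lambda_0$ cut the circle $|\lambda|=|\lambda_0|$ into two arcs. Let $\Gamma_+$ be the one on which $|y|\le|y_0|$, and $\Gamma_-$ the other. The arc $\Gamma_+$ subtends the angle $2\pi p_3$.

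The coupling function (see [20]) is the translation invariant inverse of $K$ given by
$$P(b(n,k),w(0,0))=\pm\frac1{2\pi i}\int_{\Gamma_\pm}\lambda^{n-1}y^{k-1}\,d\lambda .\tag{4.1}$$
Here the upper sign is taken for $k\ge1$, the lower sign for $k\le 0$, and the arcs are oriented counterclockwise. It satisfies
$$P(b,w)=\operatorname{Re}\Big[\frac{\epsilon i}{\pi}\,\frac{e^{\sigma(b-w)}}{t_3\,\xi(b-w)}\Big]+O\Big(\frac{|e^{\sigma(b-w)}|}{|b-w|^2}\Big),\qquad\epsilon=\operatorname{sgn}\operatorname{Im}\lambda_0 .\tag{4.2}$$

Now let $x$ be the monomer $w(-1,0)$ or $b(-1,1)$, of charge $q$, and let $x'=x+1$. Let $K_x$ be the matrix with a pendant vertex at $x$ and with minus signs on the edges $w(n,0)b(n,1)$, $n<0$. The face $f_x$ then contains both $x$ and $x'$. Put
$$(b_x,w_x)=(x^*,x')\ \text{ if }q=1,\qquad (b_x,w_x)=(x',x^*)\ \text{ if }q=-1 .$$
We say that $u$ has *order* $\nu$ and *amplitude* $c$ if
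$$u(z)=\operatorname{Re}\big[c\,e^{\sigma(z-x)}\xi^\nu\big]+O\big(|c\,e^{\sigma(z-x)}|\langle z-x\rangle^{\nu-1}\big).$$
Here $\xi$ is measured from the center of $f_x$, and the power is the principal one.

**Proposition 4.1.** *There are nonzero numbers $\alpha,\beta$, depending smoothly on $t$, such that the following hold, locally uniformly in $t$.*

*(a) For each $c\in\mathbb C$ there is a real solution $u_c$ of $K_xu=0$ of order $-q/2$ and amplitude $c$. It satisfies $u_c(b_x)=\operatorname{Re}(\alpha c)$.*

*(b) There is a real solution $s$ of $K_xs=\delta_{w_x}$ of order $-q/2-1$ and amplitude $\beta$. It satisfies*
$$|s(b_x)|=|\lambda_0|^{-q},\qquad\alpha\beta=-q\,s(b_x).\tag{4.3}$$

*(c) If $K_xu=0$ and $u(z)=O(|e^{\sigma(z)}|\langle z\rangle^{-q/2-\varepsilon})$ for some $\varepsilon>0$, then $u=0$. The same holds for $K$, with $q=0$.*

*Proof.* Let $Q=(\lambda-\lambda_0)(\lambda-\bar\lambda_0)$. Let $W_\pm$ be the branch of $\sqrt Q$ on $\mathbb C\setminus\Gamma_\pm$ that is asymptotic to $\lambda$ at infinity. The two branches are equal outside the circle and opposite inside it. For a real rational function $R$ with poles only at $0,\infty,\lambda_0,\bar\lambda_0$, define
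$$u_R(n,k)=\frac1{2\pi i}\oint\lambda^ny^{k-1}\frac{R}{W_\pm}\,d\lambda .$$
The contour is a small positive loop around $\Gamma_+$ for $k\ge1$, and around $\Gamma_-$ for $k\le0$.

Clearly $Ku_R=0$ at $w(n,k)$ for $k\ne0$. Let $I_n$ and $J_n$ be the coefficients of $\lambda^{-1}$ in the expansions of $\lambda^nR/W_+$ at $\infty$ and at $0$. Expanding the loops gives
$$u_R(n,1)=I_n-J_n,\qquad u_R(n,0)+u_R(n+1,0)=-I_n-J_n .$$
So the signed sum at $w(n,0)$ is $-2J_n$ for $n\ge0$ and $-2I_n$ for $n<0$. If $x$ is white, we cancel the sum at $x$ by setting $u_R(x^*)=2I_{-1}$.

To find the asymptotics, bend the arc slightly, keeping its endpoints fixed: towards $0$ if $n>0$, and away from $0$ if $n<0$. On the new arc,
$$|\lambda^ny^k|\le|\lambda_0^ny_0^k|\exp\big(-c(|n|+|k|)\operatorname{dist}(\lambda,\{\lambda_0,\bar\lambda_0\})\big).$$
So only the endpoints contribute. For $\lambda=\lambda_0(1+v)$ we have $\lambda^ny^k=\lambda_0^ny_0^k\exp(\xi v+O(|v|+|\xi||v|^2))$. We now apply Hankel's formula
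$$\frac1{2\pi i}\oint e^{\xi v}v^{-\nu-1}dv=\frac{\xi^\nu}{\Gamma(\nu+1)} .$$
Since $W_+=W_-$ for $v>0$, both loops give the principal branch of $\xi^\nu$. We find that for $R=R_0Q^m$, the function $u_R$ has order $-m-\frac12$ and amplitude
$$\kappa\,R_0(\lambda_0)\,(\lambda_0\theta)^m/\Gamma(\tfrac12-m),\qquad\theta=\lambda_0-\bar\lambda_0 .$$
Here $\kappa\neq0$ is smooth in $t$ and independent of $R$. The same endpoint analysis gives (4.2).

Take $T=r_0+r_1\lambda$ with $r_0,r_1$ real. Then $T(\lambda_0)$ is an arbitrary complex number, and $r_1=\operatorname{Re}[2T(\lambda_0)/\theta]$. The formulas above give the following table.

| $q$ | $R$ | $K_xu_R$ | amplitude | $u_R(b_x)$ |
|---|---|---|---|---|
| $1$ | $T$ | $0$ | $\kappa T(\lambda_0)/\sqrt\pi$ | $2r_1$ |
| $1$ | $Q/\lambda$ | $-2W_+(0)\,\delta_{w_x}$ | $-\kappa\theta/(2\sqrt\pi)$ | $2$ |
| $-1$ | $\lambda T/Q$ | $0$ | $2\kappa T(\lambda_0)/(\sqrt\pi\,\theta)$ | $r_1$ |
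| $-1$ | $1$ | $-W_+(0)^{-1}\delta_{w_x}$ | $\kappa/\sqrt\pi$ | $1$ |

Thus $\alpha=4\sqrt\pi/(\kappa\theta)$ for $q=1$, and $\alpha=\sqrt\pi/\kappa$ for $q=-1$. Since $|W_+(0)|=|\lambda_0|$, parts (a) and (b) follow.

For (c), we may assume $\varepsilon<\frac12$. Regard $\hat u_k=\sum_nu(n,k)\lambda^{-n-1}$ as a distribution on the circle. Then $\hat u_{k+1}=y\hat u_k$ for $k\neq0$. The growth bound forces $\hat u_k$ to be supported on $\Gamma_+$ for $k\ge1$, and on $\Gamma_-$ for $k\le0$.

Write $\hat u_1=\Psi_{\rm out}+\Psi_{\rm in}$, the sums over $n\ge0$ and over $n<0$. The equations in row $0$ say that $y\hat u_0=\Psi_{\rm out}-\Psi_{\rm in}+2a$ for a constant $a$, which vanishes if $q=-1$. Define $\Psi$ to be $(\Psi_{\rm out}+a)/W_-$ outside the circle and $(\Psi_{\rm in}-a)/W_-$ inside it. Its two boundary values agree on both open arcs, so $\Psi$ is holomorphic except at $\lambda_0,\bar\lambda_0$.

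Near the circle, $|\Psi|$ is at most a constant times the distance to the circle raised to the power $q/2-3/2+\varepsilon$. As $\log|\Psi|$ is subharmonic, the same bound holds with the distance to $\{\lambda_0,\bar\lambda_0\}$.

If $q=1$, then $\Psi$ is entire and vanishes at infinity. If $q=-1$, then $\Psi$ has at most simple poles and is $O(\lambda^{-2})$ at infinity, so it is a multiple of $1/Q$; moreover $\Psi(0)=u(x)/W_-(0)=0$. In both cases $\Psi=0$, so $\hat u_1=y\hat u_0=0$. Since $y\neq0$ on $\Gamma_-$, all the $\hat u_k$ vanish.

For $K$ itself, the Fourier transform of $u/|e^{\sigma}|$ is supported at two points. Such a function cannot tend to zero unless it vanishes. ∎

## 5. A bound on the inverse Kasteleyn matrix

We first explain how to join an exact solution to an approximate one.

**Lemma 5.1.** *Let $x\in NU$, let $\sigma=dS(x/N)$, and let $r$ be large with $r^3=O(N)$. On the annulus $r\le|z-x|\le4r$, suppose that $Ku=0$, that $u$ has order $\nu$ and amplitude $c$, and that $f$ is holomorphic in $\zeta_z$ with $F(x)f=c\,\xi^\nu(1+O(1/r))$. Both $u$ and $f$ may be two-valued.*

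*Pass from $u$ to $\operatorname{Re}(Ff)$ between the radii $2r$ and $3r$, by a cutoff with gradient $O(1/r)$. Then $K$ applied to the resulting function is $O(|c|\,r^{\nu-2}\Lambda(z)/\Lambda(x))$ in the transition zone. The analogous statement holds for $K^T$ and $F^\dagger$.*

*Proof.* We have $F(z)=F(x)e^{\sigma(z-x)}(1+O(r^2/N))$ and $r^2/N=O(1/r)$. So the two functions differ by $O(|c|r^{\nu-1}\Lambda(z)/\Lambda(x))$. The commutator of $K$ with the cutoff gains a factor $1/r$. The remaining term is bounded by Lemma 3.1. ∎

**Lemma 5.2.** *Suppose that $u$ is real, and that $Ku=0$ and $|u|\le\Lambda$ on a disc of large radius $d$ in $NU$. Then on the concentric disc of radius $d/2$,*
$$u=\operatorname{Re}(Ff)+O(d^{-1/3}\Lambda),$$
*where $f$ is holomorphic in $\zeta_z$ and $f=O(1)$.*

*Proof.* Fix $b$ in the smaller disc. Use Lemma 5.1, with $r=d^{1/3}$, to join $P(b,\cdot)$ to
$$w\mapsto\operatorname{Re}\Big[\frac{\epsilon i}{\pi N}\,\frac{F(b)F^\dagger(w)}{\zeta_b-\zeta_w}\Big].$$
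The two match by (2.3) and (4.2). Call the resulting function $v$. Then $K^Tv-\delta_b$ vanishes for $|z-b|\le r$. Elsewhere in the disc it is $O(|z-b|^{-3}\Lambda(b)/\Lambda(z))$.

Let $\chi$ be a cutoff, with gradient $O(1/d)$, that equals $1$ up to radius $3d/4$ and $0$ beyond radius $7d/8$. Summing by parts,
$$u(b)=\sum_wv(w)\,K(\chi u)(w)+O(\Lambda(b)/r).$$
Here $K(\chi u)$ is $O(\Lambda/d)$ and is supported where $\chi$ varies. So we may take
$$f(\zeta)=\frac{\epsilon i}{\pi N}\sum_w \frac{K(\chi u)(w)F^\dagger(w)}{\zeta-\zeta_w}.\qquad∎$$

As $d\to\infty$, the function $f$ is determined by $u$ up to $o(1)$. This is because $F(b+1)/F(b)$ is uniformly non-real, while $f$ changes by $O(1/d)$ between neighbors.

Put
$$\rho(z)=\Lambda(z)\prod_{x\in X}\langle z-x\rangle^{-q_x/2},\qquad\Pi(\zeta)=\prod_{x\in X}\big((\zeta-\zeta_x)(\zeta-\bar\zeta_x)\big)^{-q_x/2}.$$
Since $X$ has total charge zero, $|F\Pi|$ is comparable to $\rho$ at distance at least $1$ from $X$. Also, outside $\zeta(U)$ and its mirror image, $\Pi$ is single-valued, real on the real axis, and equal to $1$ at infinity.

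**Proposition 5.3.** *Let $0<\gamma<1$. There is $\ell_0$ such that, if $N\ge\ell_0$ and $X\subset NU$ is $\ell_0$-separated, then $K_X$ is invertible and*
$$|K_X^{-1}(b,w)|\le C\,\frac{\rho(b)}{\rho(w)}\,\langle b-w\rangle^{-\gamma}\qquad(b,w\in NU).\tag{5.1}$$

*Proof.* Take $U\Subset U_1\Subset U_2$ and $\varepsilon=(1-\gamma)/2$. Given $w$, call the points of $X\cup\{w\}$ *marked*. Let $d_w(z)$ be one plus the distance from $z$ to the marked points, and put
$$\rho_w(z)=\rho(z)\langle z-w\rangle^{-\gamma}d_w(z)^{-\varepsilon}.$$

Suppose the statement fails. Then along a sequence in which $N$ and the separation tend to infinity, there are real functions $u$ with
$$K_Xu=a\,\delta_w,\qquad\max_{NU_2}|u|/\rho_w=1,\qquad a/\rho_w(w)\to0 .$$
This covers the case of singular $K_X$ too: a null vector cannot vanish on $NU_2$, since $K$ is invertible. Let the maximum be attained at $b$, and put $d=d_w(b)$. After passing to a subsequence, we are in one of three cases.

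*Case 1: $d$ is bounded.* At most one monomer stays at bounded distance from $b$. Translate $b$ to a fixed position and divide $u$ by $\rho_w(b)$. Up to a symmetry of the lattice and a change of signs, a subsequential limit is a nonzero solution of the kind excluded by Proposition 4.1(c).

*Case 2: $d\to\infty$ and $d/N\to0$.* Use the variable $Z=N(\zeta-\zeta_b)/d$. We may assume that each marked point converges or escapes to infinity. At least one of them converges.

Apply Lemma 5.2 to $u\Lambda(b)/\rho_w(b)$, on discs of radius proportional to $d$ that avoid the marked points. The resulting functions $f$ agree on overlaps up to $o(1)$, and they change sign around the monomers just as $\Pi$ does. Hence the functions $f\,|\Pi(\zeta_b)|/\Pi$ converge, along a subsequence, to a single-valued holomorphic function $h$ on the plane with finitely many punctures.

We have $h(0)\ne0$, because $|u(b)|=\rho_w(b)$. The bound $|u|\le\rho_w$ shows that $h$ tends to zero at infinity. It also shows that $h$ grows at each puncture with exponent at most $\gamma+\varepsilon<1$. So the punctures are removable and $h=0$, a contradiction.

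*Case 3: $d$ is comparable to $N$.* Normalize $u$ by the same factor. Lemma 5.2 again gives a limit $f$, now a function of $\zeta$, on the interior of $\zeta(U_2)$ with the limits of the marked points removed.

Let $\chi(z/N)$ be a smooth cutoff that equals $1$ near $U$ and is supported in the interior of $U_1$. Then $(1-\chi)u=K^{-1}g$, where $g=K((1-\chi)u)$ is $O(\Lambda/N)$ and is supported where $\chi$ varies. By (2.1), on compact subsets of $L$ outside the support of $\chi$ we have $u=\operatorname{Re}(Ff_N)+o(\Lambda)$, with
$$f_N(\zeta)=\frac1N\sum_vg(v)\Big(\frac{H(v)}{\zeta-\zeta_v}+\frac{\overline{H(v)}}{\zeta-\bar\zeta_v}\Big)=O(1).$$
So $f$ extends across the real axis by reflection and vanishes at infinity. As in Case 2, $f/\lim\Pi$ is single-valued and has only removable singularities. Hence $f=0$, which contradicts $|u(b)|=\rho_w(b)$. ∎

## 6. Moving two monomers

Put $\delta=\min(\frac14,\delta_0)$ and $\gamma=1-\delta/4$. Let $e^{\Phi(X)}$ be the value predicted by Theorem 2.1 for the monomers $X$, that is, $\mathcal P\prod_{x\in X}c_1(p(x/N))$. For well separated $X$, define
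$$\mathcal E(X)=\log\frac{\mathrm M(D_N\setminus X)}{\mathrm M(D_N)}-\Phi(X).$$
In this section we show that $\mathcal E$ is nearly a sum of one-point terms.

Fix two monomers $x_1,x_2\in X$ and unit lattice steps $x_i\to x_i'$. Let $d_i$ be the distance from $x_i$ to the rest of $X$, and let $d_{12}=|x_1-x_2|$. Take $f_{x_i}$ to be the face containing $x_i$ and $x_i'$.

After permuting $e_1,e_2,e_3$, separately for each $i$, we are in the setting of Section 4, with $t$ evaluated at $x_i/N$. Write $b_i,w_i,\alpha_i,\beta_i,s_i,\xi_i$ for the objects defined there. Choose the signs of $K_X$ to agree with those of Section 4 within distance $d_i/3$ of $x_i$.

Deleting row $w_i$ and column $b_i$ of $K_X$ amounts to moving $x_i$ to $x_i'$. Put $g_{ij}=K_X^{-1}(b_i,w_j)$. By Jacobi's identity, moving $x_i$ multiplies the number of tilings by $|g_{ii}|$, and moving both monomers multiplies it by
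$$|g_{11}g_{22}-g_{12}g_{21}|.\tag{6.1}$$

Let $\Delta_i=N^{-1}(\partial_{x_i'-x_i}\zeta)(x_i/N)$, so that $\zeta_z-\zeta_i\approx\Delta_i\xi_i$ near $x_i$. Put
$$F_i=F(x_i)\,\Delta_i^{-q_i/2}\lim_{\zeta\to\zeta_i}(\zeta-\zeta_i)^{q_i/2}\Pi(\zeta),\qquad\tau_i=\beta_i\Delta_i/F_i .$$
The sign of $F_i$ is chosen so that $F(x_i)\Pi\approx F_i\xi_i^{-q_i/2}$ near $x_i$. Note that $|F_i|$ is comparable to $\rho(x_i)$.

**Lemma 6.1.** *For $\{i,j\}=\{1,2\}$ we have $g_{jj}=s_j(b_j)+O(d_j^{-\delta})$ and*
$$g_{ij}=\operatorname{Re}\Big[\alpha_iF_i\Big(\frac{\tau_j}{\zeta_i-\zeta_j}+\frac{\bar\tau_j}{\zeta_i-\bar\zeta_j}\Big)\Big]+O\Big(\frac{\rho(x_i)}{\rho(x_j)}\,d_{12}^{-\gamma}\big(d_1^{-\delta}+d_2^{-\delta}\big)\Big).$$

*Proof.* We construct an approximation $\tilde u$ to column $w_j$ of $K_X^{-1}$. Let
$$h(\zeta)=\frac{\tau_j}{\zeta-\zeta_j}+\frac{\bar\tau_j}{\zeta-\bar\zeta_j},\qquad m(z)=\frac{\rho(z)}{\rho(x_j)\langle z-x_j\rangle}.$$
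Start from $\operatorname{Re}(F\Pi h)$, which is $O(m)$, and modify it in three ways.

1. Near $x_j$, replace it by $s_j$. Near $x_i$, replace it by the solution $u_c$ with $c=F_ih(\zeta_i)$. Join the pieces by Lemma 5.1, with $r=d_j^{1/3}$ and $r=d_i^{1/3}$ respectively. The amplitudes match by the choice of $\tau_j$ and $c$.

2. Within distance $2$ of each other monomer, and on its pendant vertex, replace it by $0$.

3. Take $U\Subset U_1\Subset U_2\Subset U_3$. Outside $\zeta(U)$ and its mirror image, $\Pi h$ is holomorphic, real on the real axis, and zero at infinity. By Cauchy's formula, outside $\zeta(U_1)$ it is an integral of functions $f_c$ with poles on $\zeta(\partial U_1)$. Replace the integral by a Riemann sum with $O(N)$ terms, and apply (3.2) to each term. This gives a combination $u_{\rm out}$ of columns of $K^{-1}$. It satisfies $Ku_{\rm out}=0$ outside $NU_2$, and it equals $\operatorname{Re}(F\Pi h)+O(N^{-\delta_0}m)$ on $N(U_3\setminus U_2)$. Pass to $u_{\rm out}$ across this annulus by a smooth cutoff.

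Let $e=K_X\tilde u-\delta_{w_j}$, and let $d(z)$ be one plus the distance from $z$ to $X$. Then $e$ vanishes outside $NU_3$, and within distance $d_k^{1/3}$ of $x_k$ for $k=1,2$. Elsewhere, by Lemmas 3.1 and 5.1, it is $O(m/d^2)$, plus $O(N^{-1-\delta_0}m)$ on the outer annulus.

By (5.1), applied on $U_3$, we have for $k=1,2$
$$|(K_X^{-1}e)(b_k)|\le C\,\frac{\rho(x_k)}{\rho(x_j)}\Big(\sum_z{}'\,\langle z-x_k\rangle^{-\gamma}\langle z-x_j\rangle^{-1}d(z)^{-2}+N^{-\gamma-\delta_0}\Big).$$
The prime indicates that the two small discs are omitted. Bounding $d(z)^{-2}$ by $\sum_{x\in X}\langle z-x\rangle^{-2}$, we see that
$$\sum_{|z-x_k|\ge d_k^{1/3}}\langle z-x_k\rangle^{-3/4}d(z)^{-2}=O(d_k^{-1/4}).\tag{6.2}$$

For $k=j$ this gives the first claim, as $\tilde u(b_j)=s_j(b_j)$. For $k=i$, split the sum according to which of $x_1,x_2$ is closer to $z$. The factor belonging to the farther one is $O(d_{12}^{-\gamma})$, and (6.2) bounds what remains. Since $\tilde u(b_i)=\operatorname{Re}(\alpha_ic)$, the second claim follows. ∎

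A step of $x_j$ changes $\Phi$ by $-q_j\log|\lambda_0|+O(1/d_j)$. So by (4.3) and Lemma 6.1,
$$\text{a step of }x_j\text{ changes }\mathcal E\text{ by }O(d_j^{-\delta}).\tag{6.3}$$

Fix $\eta>0$. A *fan of width $\ell$* is a system of paths $x_i(s)$ in $NU$, made of unit lattice steps, one starting at each monomer $x_i$, such that
$$|x_i(s)-x_j(t)|\ge\eta\,(\ell+s+t)\qquad(i\ne j),$$
and such that each path turns at most $1/\eta$ times while $\ell+s$ doubles.

**Lemma 6.2.** *Given a fan of large width $\ell$, let $X'$ be the set of its endpoints. Let $X^{(i)}$ be obtained from $X$ by moving only $x_i$ to its endpoint. Then*
$$\mathcal E(X')-\mathcal E(X)=\sum_i\big(\mathcal E(X^{(i)})-\mathcal E(X)\big)+O(\ell^{-\delta/2}).$$
*The same holds with starting points and endpoints interchanged.*

*Proof.* Keep all monomers but two, say $x_1$ and $x_2$, fixed at either end of their paths. By telescoping, it suffices to show that the mixed difference of $\mathcal E$ between the ends of the two remaining paths is $O(\ell^{-\delta/2})$. This mixed difference is the sum of those for all pairs of steps.

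For one pair of steps, (6.1) shows that the mixed difference of $\log\mathrm M$ is $\log|1-g_{12}g_{21}/(g_{11}g_{22})|$. By (4.3), we have $\alpha_iF_i/s_i(b_i)=-q_i\Delta_i/\tau_i$. Let each of the superscripts $a,b,a',b'$ stand for either the identity or complex conjugation. By Lemma 6.1, the mixed difference of $\log\mathrm M$ equals
$$\frac{q_1q_2}4\sum_{a,b,a',b'}\frac{(\Delta_1/\tau_1)^a\,\tau_1^{a'}\,(\Delta_2/\tau_2)^{b'}\,\tau_2^{b}}{(\zeta_1^a-\zeta_2^b)(\zeta_1^{a'}-\zeta_2^{b'})}+O\Big(d_{12}^{-2\gamma}\big(d_1^{-\delta}+d_2^{-\delta}\big)\Big).\tag{6.4}$$

The four terms with $a=a'$ and $b=b'$ give
$$\frac{q_1q_2}4\sum_{a,b}\frac{\Delta_1^a\Delta_2^b}{(\zeta_1^a-\zeta_2^b)^2}.$$
Up to $O(d_{12}^{-3})$, this is the mixed difference of $\frac12q_1q_2\log\big(|\zeta_1-\zeta_2||\zeta_1-\bar\zeta_2|\big)$, and hence of $\Phi$.

The error terms add up to at most a constant times
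$$\sum_{s,t\ge0}(\ell+s+t)^{-2+\delta/2}(\ell+s)^{-\delta}=O(\ell^{-\delta/2}).$$

It remains to treat the other twelve terms. A term with $a\ne a'$ contains $(\bar\tau_1/\tau_1)^{\pm1}$. It therefore has the form $e^{\pm2iN\operatorname{Im}S(x_1/N)}\Theta$, where $\Theta=O(d_{12}^{-2})$. Along a straight piece of the path of $x_1$, the factor $\Theta$ changes by $O(d_{12}^{-2}d_1^{-1})$ per step. The ratio of consecutive values of the exponential stays away from $1$, by property (a), and changes by $O(1/N)$ per step.

Sum by parts on each straight piece. Since there are boundedly many pieces while $\ell+s$ doubles, the total contribution is at most a constant times
$$\sum_{s,t\ge0}(\ell+s+t)^{-2}(\ell+s)^{-1}=O(1/\ell).$$
The terms with $b\ne b'$ are treated in the same way, along the path of $x_2$. ∎

**Proposition 6.3.** *Fix the number $2n$ of monomers. For each large $N$ there is a function $a$ on the unit triangles of $NU$ such that, for large $\ell$ and all $\ell$-separated $X\subset NU$,*
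$$\mathcal E(X)=\sum_{x\in X}a(x)+O(\ell^{-\delta/2}).$$
*Moreover, $a(x')-a(x)\to0$ uniformly as $N\to\infty$, whenever $x'-x$ is a unit lattice step.*

*Proof.* Take $U\Subset U_1$, and first let $X\subset NU_1$ be $\varepsilon N$-separated, for a fixed $\varepsilon>0$. Fix a reference set $X^0$ of $2n$ monomers at distinct macroscopic positions outside $U_1$.

Match $X^0$ to $X$ in any way that preserves colors. Prescribed pairs of points in a connected open set can be joined by disjoint polygonal arcs. By compactness, there is therefore a fan of width $N$ from $X^0$ to $X$, with $\eta$ and the ambient set independent of $X$. Lemma 6.2 gives
$$\mathcal E(X)=\sum a_i(x_i)+O(N^{-\delta/2}),$$
where $a_i(x)$ is the value of $\mathcal E$ after moving the $i$th point of $X^0$ to $x$, minus $(1-\frac1{2n})\mathcal E(X^0)$. Averaging over all matchings gives a single function $a$. The last assertion of the proposition follows from (6.3).

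Now let $X\subset NU$ be $\ell$-separated. Choose rotated axes such that $|\operatorname{Re}(x-x')|\ge c|x-x'|$ for all $x,x'\in X$, where $c>0$ depends only on $n$. Number the monomers from left to right, and let $\varepsilon=c/(4n)$. Consider the rays $x_k+s(i+\varepsilon k)$, $s\ge0$.

Applying the linear form $\operatorname{Re}z-\varepsilon(k+\frac12)\operatorname{Im}z$ shows that the $k$th ray and any later one satisfy the fan inequality. Approximate the rays by lattice paths, within a small multiple of $\ell+s$, and stop them after a small multiple of $N$ steps. This gives a fan of width $\ell$ in $NU_1$.

The second form of Lemma 6.2 expresses $\mathcal E(X)$ through configurations in which all monomers, except at most one, are at their endpoints. These configurations are macroscopically separated. Substituting the formula already proved for them gives the result. ∎

## 7. A limit formula for changing the shape of a gap

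Let $O$ and $Y$ be finite sets of unit triangles with the same charge, where $Y$ is $\ell_0$-separated and possibly empty. We write $-O$ for the image of $O$ under the half-turn about $0$, which interchanges the colors.

**Proposition 7.1.** *There are numbers $r(O,Y;p)\ge0$, continuous in $p$ and independent of the regions $D_N$, with the following property. Let $X\subset NU$ be $\ell_0$-separated and contain translates $z_i+Y_i$ of fixed sets $Y_i$. Suppose that $N$, the distances between the $z_i$, and their distances to the other monomers all tend to infinity. Then replacing each $z_i+Y_i$ by $z_i+O_i$ multiplies the number of tilings by*
$$\prod_ir\big(O_i,Y_i;p(z_i/N)\big)+o(1).$$
*Moreover, $r(-O,-Y;p)=r(O,Y;p)$.*

*Proof.* The sets $O_i$ and $Y_i$ have the same charge, so the signs need only be changed near $z_i$. After padding with identity blocks, the new matrix differs from $K_X$ by fixed finite matrices $Z_i$ located at the points $z_i$. The ratio is therefore the finite determinant $|\det(I+\sum Z_iK_X^{-1})|$. Conjugate by the numbers $\rho(z_i)$. By (5.1), the blocks joining different points $z_i$ then tend to zero.

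Consider the block at one point $z$, and assume that $p(z/N)\to p$. This determines $\operatorname{Re}\sigma$. Fix the signs near $z+Y$, and translate $z$ to the origin. Let $K_Y$ be the limiting matrix on the whole plane, and let $q$ be the charge of $Y$.

By (5.1), the column $w$ and the row $b$ of $K_X^{-1}$ have subsequential limits $u$ and $v$, which satisfy
$$K_Yu=\delta_w,\quad |u(z')|\le C|e^{\sigma(z')}|\langle z'\rangle^{-q/2-\gamma},$$
$$K_Y^Tv=\delta_b,\quad |v(z')|\le C|e^{-\sigma(z')}|\langle z'\rangle^{q/2-\gamma}.$$
For any two functions with these properties, summation by parts over a disc of radius $d$ gives $u(b)-v(w)=O(d^{1-2\gamma})$. Hence $u(b)=v(w)$.

So all subsequential limits coincide, and they depend only on $Y$ and $p$. This proves convergence, and with it continuity in $p$. The half-turn takes the conditions on rows for $-Y$ to the conditions on columns for $Y$. It therefore transposes all the matrices involved, which proves the symmetry. ∎

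For $Y=\emptyset$, this uniqueness shows that the limiting inverse is the coupling function $P$. We use it to evaluate one family of ratios. Let
$$O_{k,m}=\{w(0,0),\dots,w(k-1,0)\}\cup\{b(m,1),\dots,b(m+k-1,1)\}.$$
Because of forced lozenges, removing $O_{k,m}$ is equivalent to removing two opposite triangles of side $k$. Their centroids differ by $m+ke_3$.

**Lemma 7.2.** *As $m\to\infty$,*
$$r(O_{k,m},\emptyset;p)\sim|\lambda_0|^{km}\,\frac{G(1+k/2)^4}{(2\pi)^k}\Big(\frac{2\sin\pi p_3}m\Big)^{k^2/2}.$$

*Proof.* By (4.1), $P(b(l,1),w(0,0))=|\lambda_0|^lP_l$, where $P_l=\frac1{2\pi}\int e^{il\phi}d\phi$ is taken over an arc of length $2\pi p_3$. The endpoints of this arc are at distance $2\sin\pi p_3$. We may put the sign $(-1)^k$ on the edges $w(l,0)b(l,1)$ with $k\le l<m$, and plus signs on all other edges that remain after the removal.

Suppose $k$ is even. Then $r$ is $|\lambda_0|^{km}$ times the modulus of
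$$\det(P_{m+i-j})_{i,j=1}^k=\frac1{k!\,(2\pi)^k}\int\prod_je^{im\phi_j}\prod_{j<l}|e^{i\phi_j}-e^{i\phi_l}|^2\,d\phi .$$
Deform each arc to the two radii through its endpoints, and apply Watson's lemma. Having $l$ variables at one endpoint gives a term of order $m^{-l^2-(k-l)^2}$, so $l=k/2$ dominates. The claim follows from
$$\int_{\mathbb R_+^l}\prod_{i<j}(v_i-v_j)^2e^{-\sum v_i}\,dv=l!\,G(l+1)^2 .$$

Suppose $k$ is odd. Expanding the finite-rank perturbation gives
$$r=|\lambda_0|^{km}\,2^{-k}\,\big|\det(\delta_{ll'}-2P_{l-l'})\big|,\qquad k\le l<m+k,\quad 0\le l'<m .$$
This is a Toeplitz determinant of order $m$. Up to a constant of modulus one, its symbol is
$$\prod_{j=1,2}e^{i\beta(\phi-\phi_j-\pi)},\qquad 0<\phi-\phi_j<2\pi,\quad\beta=\pm k/2,$$
with $|e^{i\phi_1}-e^{i\phi_2}|=2\sin\pi p_3$. For such a symbol with real $\beta\notin\mathbb Z$, the Fisher–Hartwig theorem (Ehrhardt [16]; see [14, Theorem 1.1]) states that the modulus of the determinant is asymptotic to
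$$m^{-2\beta^2}|e^{i\phi_1}-e^{i\phi_2}|^{2\beta^2}G(1+\beta)^2G(1-\beta)^2 .$$
By the reflection formula for $\Gamma$, we have $|G(1-k/2)|=\pi^{-k/2}G(1+k/2)$. This gives the claim. ∎

For the two triangles above, as $N\to\infty$ with $m$ fixed, the product (2.5) tends to
$$|\lambda_0|^{km}|t_3|^{k^2}\,|t_3\,\xi(m+ke_3)|^{-k^2/2}.$$
Since $2\sin\pi p_3/|t_3|=\prod_j(2\sin\pi p_j)^{1/3}$, Lemma 7.2 can be restated as
$$\lim_{m\to\infty}\frac{r(O_{k,m},\emptyset;p)}{\lim_N\mathcal P}=c_k(p)^2 .\tag{7.1}$$

## 8. Proof of Theorem 2.1

We first treat monomers. Call a translate of $O_{1,m}$ a *pair*, and call a quantity *small* if it tends to zero when first $N\to\infty$ and then $m\to\infty$. By Proposition 7.1 and (7.1),
$$\text{adding a pair far from all other monomers changes }\mathcal E\text{ by a small amount.}\tag{8.1}$$

**Proposition 8.1.** *For a fixed number $2n$ of monomers, $\mathcal E(X)\to0$ uniformly over $\ell$-separated $X\subset NU$ as $\ell\to\infty$.*

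*Proof.* By (8.1) we may assume $n\ge2$. By Proposition 6.3, it suffices to show that $a(w)+a(b)\to0$ uniformly, for white $w$ and black $b$. By compactness, we may work along sequences of points whose rescaled positions converge.

For such a sequence $z$ of lattice vertices, let $a^+(z)$ and $a^-(z)$ be the values of $a$ at a white and at a black triangle at bounded distance from $z$. By Proposition 6.3, these are well defined up to $o(1)$.

Place $n$ pairs at points $z_1,\dots,z_n$ with distinct limits. By (8.1) and Proposition 6.3, the sum $\sum_i(a^+(z_i)+a^-(z_i))$ is small. It does not depend on $m$, so it tends to zero. As the $n$ points are arbitrary, it follows that
$$a^+(z)+a^-(z)\to0\quad\text{for every sequence }z.\tag{8.2}$$

Now let $x$ and $y$ have distinct limits. Let $Y$ consist of two white triangles at horizontal distance $m$, and put
$$X'=(x+Y)\cup(y-Y),\qquad X''=(x-Y)\cup(y+Y).$$
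Add $n-2$ pairs to each of these sets. By (8.1), (8.2) and Proposition 6.3, the two quantities
$$\mathcal E(X')-2\big(a^+(x)+a^-(y)\big),\qquad\mathcal E(X'')+2\big(a^+(x)+a^-(y)\big)\tag{8.3}$$
are small. In particular, $\mathcal E(X')+\mathcal E(X'')$ is bounded for fixed large $m$. We claim that $\mathcal E(X')-\mathcal E(X'')\to0$ for fixed large $m$.

Let $O$ consist of two white triangles at horizontal distance $1$. They lie on a common face, so removing them requires no change of signs. Thus the correlation of $x+O$ and $y-O$ is the modulus of a $2\times2$ minor of $K^{-1}$. Let $w,w'$ and $b,b'$ be the four triangles removed. By (2.1), this modulus is asymptotic to
$$N^{-2}\,\big|\operatorname{Im}H(w)\overline{H(w')}\big|\,\big|\operatorname{Im}F(b)\overline{F(b')}\big|\,\big(|\zeta_x-\zeta_y|^{-2}-|\zeta_x-\bar\zeta_y|^{-2}\big).$$
The two imaginary parts are asymptotic to $|H(x)|^2j(x/N)$ and $|F(y)|^2j(y/N)$, with the same positive continuous function $j$. So the correlation is asymptotic to $N^{-2}e^{2V(x)-2V(y)}T_1$, where $T_1>0$ is a symmetric function of the limits of $x/N$ and $y/N$.

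Directly from its definition, $e^{\Phi(X')}\sim N^{-2}e^{2V(x)-2V(y)}T_2$, where $T_2>0$ is also symmetric. Let $r_x$ and $r_y$ be the values of $r(O,Y;p)=r(-O,-Y;p)$ at the two limit points. Proposition 7.1 gives
$$\big(r_xr_y+o(1)\big)\,e^{\mathcal E(X')}=T_1/T_2+o(1).$$
By symmetry, the same equation holds for $X''$. If $r_xr_y$ were zero, both $\mathcal E(X')$ and $\mathcal E(X'')$ would tend to $+\infty$. This is impossible, since their sum is bounded. Hence they have the same finite limit, and the claim follows.

By (8.3), we conclude that $a^+(x)+a^-(y)\to0$. If $x$ and $y$ have the same limit, apply this to $(x,z)$ and to $(z,y)$ for a third point $z$, and use (8.2). ∎

*Proof of Theorem 2.1.* Let $O$ be a gap of charge $q$ with marked point $o$. Let $Y_m$ consist of $|q|$ monomers of the sign of $q$, spaced $m$ apart in a row. Define
$$c^{(m)}(O;p)=r(O,Y_m;p)\;c_1(p)^{|q|}\prod_{y\in Y_m}e^{-q_y\operatorname{Re}\sigma(y-o)}\prod_{\{y,y'\}\subset Y_m}|t_3\,\xi(y-y')|^{1/2}.$$

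Replace each $O_i$ by the corresponding set $Y_m$, and call the union $X$. For fixed $m$, the quantity $e^{\Phi(X)}$ is asymptotic to $\mathcal P$ times the product, over the gaps, of the factors that follow $r$ in this definition. By Proposition 7.1,
$$\frac{\mathrm M\big(D_N\setminus\bigcup O_i\big)}{\mathrm M(D_N)}=\Big(\prod_ic^{(m)}\big(O_i;p(x_i/N)\big)+o(1)\Big)\,e^{\mathcal E(X)}\,\mathcal P.\tag{8.4}$$
By Proposition 8.1, we have $|\mathcal E(X)|\le\varepsilon_m$, where $\varepsilon_m\to0$.

Apply (8.4) to the system formed by $O$ and $|q|$ distant monomers of the opposite sign. The left side does not depend on $m$. Hence
$$c^{(m)}(O;p)\le e^{\varepsilon_m+\varepsilon_{m'}}c^{(m')}(O;p)$$
for all large $m$ and $m'$. So $c^{(m)}(O;p)$ converges, locally uniformly in $p$, to a continuous limit $c(O;p)$. Letting $m\to\infty$ in (8.4) proves (2.4).

By Proposition 7.1, we have $c(-O;p)=c(O;p)$. Apply (2.4) to the two triangles of Lemma 7.2, letting first $N$ and then $m$ tend to infinity. Comparison with (7.1) gives (2.6). ∎

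*Proof of Corollary 2.2.* For $k=2$, equation (2.2) is quadratic in $\zeta$, with coefficients that are affine functions of the point. As $\zeta$ runs over the real line, it describes the tangents to the arctic curve. For the regular hexagon, this curve is the circle $|z|=\sqrt3/2$ [13]. Its tangents are also given by
$$z/\omega+\bar z\omega=\sqrt3,\qquad|\omega|=1 .$$
Hence $\zeta$ or $\bar\zeta$ is a Möbius function of the root $\omega=z/\sqrt3+O(|z|^3)$ of this equation.

Differentiating shows that $d\omega$ is proportional to $dz+\omega^2d\bar z$. By (2.3), the $|t_j|$ are proportional to $|E_j+\omega^2\bar E_j|$. Their product is $1$, and $E_j=\sqrt3\,ie_j$ is a cube root of unity. Therefore
$$\partial_{e_j}\operatorname{Re}S=\log|t_j|=-\operatorname{Im}(e_jz^2)/\sqrt3+O(|z|^4).$$
It follows that $V(x)=V(0)+\operatorname{Im}x^3/(3\sqrt3N^2)+o(1)$ for $x=O(N^{2/3})$.

Finally, $|\zeta_i-\zeta_j|\sim|\mu(0)||x_i-x_j|/N$ and $|\zeta_i-\bar\zeta_j|\to2\operatorname{Im}\zeta(0)$. In (2.5), the powers of $|\mu(0)|/N$ and of $2\operatorname{Im}\zeta(0)$ both have exponent $\frac14(\sum q_i)^2=0$. ∎

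## 9. Concluding remarks

We have shown that the interaction of gaps with an arctic curve is described by the method of images, in the conformal coordinate of the limit shape. The region enters the proof only through (2.1), a statement about tilings without gaps. Huang [19] has recently constructed uniform approximations to $K^{-1}$ for a much larger class of polygons. Theorem 2.1 applies to each of them for which these approximations can be put in the form (2.1); we have not carried out that verification.

We do not treat systems of nonzero total charge or multiply connected liquid regions, and our gaps stay at macroscopic distance from the arctic curve. It would be interesting to know what replaces (2.5) when a gap enters the Airy window around the arctic curve and meets its own image.
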